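\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[subsection]{Remark}
\newtheorem{comm}[subsection]{Comments}

\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\phi}{\varphi}
\renewcommand{\theequation}{\alph{equation}}

\title{Straightening lines in the non-archimedean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

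\begin{document}

\begin{abstract}
We show that over a complete non-archimedean field of characteristic zero, such as $\Q_p$ or $\C_p$, every closed analytic embedding of the affine line into the affine plane becomes linear after composition with an analytic automorphism of the plane. Thus the Abhyankar--Moh--Suzuki theorem, which is false for complex entire maps, holds for non-archimedean ones. It follows that a Fatou--Bieberbach domain in the plane over such a field contains no line.
\end{abstract}

\maketitle

\section{Introduction}

We determine the complete non-archimedean fields over which the embedding theorem of Abhyankar, Moh and Suzuki holds for analytic maps. We use Berkovich spaces and write $\A^m$ for the \emph{analytic} affine space, so that a morphism $\A^m\to\A^n$ is a family of $n$ everywhere convergent power series.

\begin{theo}\label{main}
For a complete non-archimedean field $k$, the two conditions below are equivalent.
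\begin{enumerate}[\rm(i)]
\item The characteristic of $k$ is zero.
\item For every closed immersion $f\colon\A^1_k\to\A^2_k$ there is an analytic automorphism $\Phi$ of $\A^2_k$ such that $\Phi(f(z))=(z,0)$.
\end{enumerate}
\end{theo}

\begin{comm}
For (ii)$\Rightarrow$(i) we only have to check that a classical polynomial example, of the type found by Segre \cite{segre} and Nagata \cite{nagata}, cannot be straightened by a transcendental automorphism. The substance of the theorem is (i)$\Rightarrow$(ii), where nothing is assumed about the residue characteristic or about the growth of $f$.

For polynomial $f$ this implication is the theorem of Abhyankar and Moh \cite{am75} and of Suzuki \cite{suzuki}; this covers trivially valued fields, over which entire functions are polynomials. Their theorem has been extended to polynomials over $\Q$-algebras and over seminormal domains of characteristic zero \cite{bhatwadekar}. We know of no earlier result on transcendental embeddings over a non-archimedean field.
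\end{comm}

\begin{coro}\label{cor}
Assume that $k$ has characteristic zero.
\begin{enumerate}[\rm(1)]
\item Let $F$ be an analytic function on $\A^2_k$. If the analytic subspace defined by $F$ is isomorphic to $\A^1_k$, then $F$ is a component of an automorphism of $\A^2_k$.
\item An open immersion $\A^2_k\to\A^2_k$ whose image contains a closed analytic subspace of $\A^2_k$ isomorphic to $\A^1_k$ is an automorphism.
\end{enumerate}
\end{coro}

\begin{rema}
The complex-analytic picture is very different. Forstneri\v c, Globevnik and Rosay \cite{fgr} constructed proper holomorphic embeddings $\C\to\C^2$ that cannot be straightened. Buzzard and Forn\ae ss \cite{bf} found one whose complement is Kobayashi hyperbolic, and showed that any finite union of lines lies in a proper subdomain of $\C^2$ biholomorphic to $\C^2$. Thus assertion (ii) of Theorem \ref{main} and both parts of Corollary \ref{cor} are false over $\C$.
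\end{rema}

\begin{rema}\label{not-local}
Over $\Q_p$ the theorem has no counterpart for closed discs. The formula
\begin{equation}\label{segre}
z\mapsto\bigl(z^{p^2},\,z+z^{p(p+1)}\bigr)
\end{equation}
defines a closed immersion of the closed unit disc into the closed unit bidisc, because its reduction modulo $p$ is a closed immersion. No automorphism of the bidisc straightens it, because its reduction cannot be straightened (see \ref{char-p}). Our proof in mixed characteristic accordingly uses discs of arbitrarily large radius in an essential way.
\end{rema}

\subsection*{Strategy of the proof}
One reduces to a ground field $K$ which is algebraically closed, with countable non-trivial value group, and to an embedding $f=(f_1,f_2)$ with $f(0)=(0,0)$ and $f_1'(0)=1$. Let $D(r)$ be the closed disc of radius $r$, and let $R(r)$ be the maximum of $\abs{f_1}$ on it. The arc $f(D(r))$ is cut out in $D(R(r))\times\A^1$ by a Weierstrass polynomial $F_r(x,y)$, which we scale so that $\partial_yF_r(0,0)=1$. We study the \emph{tubes}
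\[U(r,\rho)=\{\abs x\leq R(r),\ \abs{F_r}\leq\rho\}\subset\A^2 .\]
Theorem \ref{main} is deduced by a limiting process from the following statement.

\begin{theo}[Long tubes are bidiscs]\label{theo-tubes}
Let $\rho>0$. For all large enough $r$ there is an analytic function $E_r$ on $U(r,\rho)$, with $E_r\circ f=z$ on $D(r)$, such that $(E_r,F_r)$ is an isomorphism from $U(r,\rho)$ onto $D(r)\times D(\rho)$.
\end{theo}

\subsection{Outline of the proof of Theorem \ref{theo-tubes}}
A sufficiently general tube has a multiplicity $e\geq1$: at its Shilov point, $F_r$ is close to the $e$-th power of a key polynomial in the sense of MacLane \cite{maclane}. If $e=1$, the tube is a bidisc. The key polynomial need not be analytic on the tube, and we replace it by an approximate root of $F_r$, as Abhyankar and Moh did \cite{am73,am75}; see also \cite{moh} for valued fields and \cite{popescu} for a survey. In residue characteristic zero this replacement costs nothing. A small disc transverse to the curve, on which $F_r$ has a single zero, then forces $e=1$ for all thin tubes, however long.

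In residue characteristic $p$ an approximate root is accurate only on a wider tube. We measure this loss with a function $V(r,\rho)$, the logarithmic volume of the tube, whose gradient in logarithmic coordinates is $(e(1-2h),1/e)$. Here $h$ counts the gaps in a set of degrees, in analogy with the semigroup at infinity of \cite{am75}. If a thin tube has $e>1$, its volume tends to zero as $r$ grows. The shape of the gradient, together with Borel's growth lemma, then provides a range of radii on which all relevant multiplicities are of comparable size. On that range a suitable approximate root would have to be both slowly varying and rapidly increasing.

\subsection{Plan of the text}
Section \ref{reminders} collects standard facts. Section \ref{tubes} develops the properties of tubes, and Section \ref{proofs} contains the proofs of the statements above.

\section{Reminders on discs and norms}\label{reminders}

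\subsection{References and notation}
We use \cite{berkovich} for analytic spaces and \cite{bgr} for normed spaces and Weierstrass theory. Throughout, $K$ is a complete algebraically closed non-archimedean field of characteristic zero whose value group $\Gamma=\abs{K^\times}$ is countable and non-trivial. For $r>0$, let $\Gamma_r$ be the countable group generated by $\Gamma$ and the rational powers of $r$.

The algebra of $D(r)$ is $K\{z/r\}$. Its Gauss norm is $\abs\cdot_r$, and the corresponding point is $\eta_r$. The Gauss norm of $D(r)\times D(\rho)$ is $\abs\cdot_{r,\rho}$. For functions of $(x,y)$ we put $\{P,Q\}=\partial_xP\,\partial_yQ-\partial_yP\,\partial_xQ$ and $Q^{[i]}=\partial_y^iQ/i!$, and we write $Q(0)$ for the value at the origin.

\subsection{Functions on discs}\label{discs}
A function on a closed polydisc is invertible exactly when its constant term strictly dominates the rest of its expansion. Its absolute value is then constant. Hence an invertible function on $\A^m$ is constant, and an invertible function on $\A^1\times D(\rho)$ depends only on the second variable.

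Let $\phi\in K\{z/r\}$ be non-zero with $\phi(0)=0$. Put $R=\abs\phi_r$, and let $n$ be the largest degree of a monomial of $\phi$ of norm $R$. Then $\phi$ has $n$ zeros in $D(r)$, counted with multiplicity. It makes $K\{z/r\}$ a free $K\{x/R\}$-module with basis $1,z,\dots,z^{n-1}$, and
\[\Bigl|\sum_{j<n}c_j(\phi)z^j\Bigr|_r=\max_j\abs{c_j}_R\,r^j .\]
For $R'\leq R$, the preimage of $D(R')$ is a finite disjoint union of closed discs.

If $r\notin\Gamma$, the field $\mathscr H(\eta_r)$ consists of the Laurent series $\sum c_iz^i$ with $\abs{c_i}r^i\to0$. Each non-zero element has exactly one monomial of maximal norm, called its dominant monomial.

\subsection{Orthogonal bases}\label{orthogonal}
Consider a finite-dimensional normed space with an orthogonal basis over a complete field. Every subspace has an orthogonal basis and an orthogonal complement \cite[\S2.4.1]{bgr}. Exterior powers carry natural norms: $\norm{u_1\wedge\dots\wedge u_m}$ is the largest of the absolute values of the $m\times m$ minors of the $u_i$, each multiplied by the norms of the corresponding basis vectors. This number does not depend on the orthogonal basis, and is unchanged by isometric embeddings of such spaces.

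\subsection{Piecewise linear functions}\label{pl}
A pair $(r,\rho)$ of positive numbers is \emph{generic} if $r\notin\Gamma$ and $\rho\notin\Gamma_r$. A real function of $(r,\rho)$ is \emph{PL} if it is continuous and if, on each compact set, its value at every point is that of one among finitely many functions
\[\alpha\log r+\beta\log\rho+\gamma,\qquad\alpha,\beta\in\Q,\quad\gamma\in\log\Gamma .\]
Slopes, gradients and segments always refer to the coordinates $(\log r,\log\rho)$. Locally, a PL function is affine on each cell of a finite arrangement of lines. These lines contain no generic point and meet only in $(\log\Gamma)^2$. At a generic point, the gradient $(\alpha,\beta)$ can be read from the value of the function. The logarithm of the Gauss norm of a non-zero convergent series is PL and convex.

\section{Tubes around an embedded line}\label{tubes}

We fix a closed immersion $f=(f_1,f_2)\colon\A^1_K\to\A^2_K$ with $f(0)=(0,0)$ and $f_1'(0)=1$. Since coherent sheaves on $\A^2$ have no higher cohomology \cite{kiehl}, there is an entire function $Q_0$ with $Q_0\circ f=z$. Conversely, the existence of such a $Q_0$ implies that $f$ is a closed immersion.

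\subsection{The equations $F_r$}
Let $R=R(r)$ and $n=n(r)$ be the numbers attached in \ref{discs} to $f_1$ on $D(r)$. The function $n$ is non-decreasing and right-continuous. We call its discontinuities \emph{jumps}; they form a discrete subset of $\Gamma$. The maximal intervals on which $n$ is constant are the \emph{plateaus}. Put
\[A_r=K\{x/R\},\qquad B_r=A_r[y],\qquad L_r=\mathscr H(\eta_R).\]
Let $P_r\in B_r$ be the characteristic polynomial of $f_2$ acting on the free $A_r$-module $K\{z/r\}$. It is monic of degree $n$.

The image of $B_r$ in $K\{z/r\}$ is a submodule of a finite $A_r$-module, hence is closed. It therefore contains $Q_0\circ f=z$, and so is everything. Comparing ranks, we get
\[B_r/(P_r)\simeq K\{z/r\}.\]
By \ref{discs}, it follows that $L_r[y]/(P_r)=\mathscr H(\eta_r)$, so $P_r$ is irreducible over $L_r$. The differential of $P_r$ at the origin is non-zero and kills $f'(0)$, so $\partial_yP_r(0)\neq0$. We put $F_r=P_r/\partial_yP_r(0)$. Along a plateau, the $F_r$ are restrictions of one another.

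\subsection{The norm of a tube}
For $\delta>0$ and $Q\in L_r[y]$, put
\[[Q]_{r,\delta}=\max_i\abs{Q^{[i]}\circ f}_r\,\delta^i .\]
This is the Gauss norm of $Q$ on the disc of radius $\delta$ centred at a root of $P_r$, over a completed algebraic closure of $L_r$. The map $\delta\mapsto\rho=[F_r]_{r,\delta}$ is an increasing bijection of $\R_+^\times$. \emph{The letters $\delta$ and $\rho$ will always be related in this way}, and we write $\norm Q_{r,\rho}=[Q]_{r,\delta}$.

The map $\pi=(x,F_r)\colon U(r,\rho)\to D(R)\times D(\rho)$ is finite and flat of degree $n$. Let $w$ be the second coordinate on its target and let $\Nm\colon B_r\to A_r[w]$ be the norm map.

\begin{lemm}\label{shilov}
The norm $\norm\cdot_{r,\rho}$ on $B_r$ is the supremum norm on $U(r,\rho)$, and it defines a point $\xi(r,\rho)$ of this tube. For $Q\in B_r$ we have
\[\norm Q_{r,\rho}^n=\abs{\Nm Q}_{R,\rho}.\]
If $\zeta\in U(r,\rho)$ satisfies $\abs{(\Nm Q)(\pi(\zeta))}=\abs{\Nm Q}_{R,\rho}$, then $\abs{Q(\zeta)}=\norm Q_{r,\rho}$.
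\end{lemm}

\begin{proof}
Over a completed algebraic closure of $L_r$, the set $\{\abs{F_r}\leq\rho\}$ is the union of the discs of radius $\delta$ centred at the roots of $P_r$. The preimage of $\eta_\rho$ consists of their Gauss points, which are conjugate because $P_r$ is irreducible. So the Gauss point of $D(R)\times D(\rho)$ has a single preimage under $\pi$, given by $\norm\cdot_{r,\rho}$.

At that Gauss point, all the roots of the characteristic polynomial of $Q$ thus have absolute value $\norm Q_{r,\rho}$. This gives the formula. It also bounds the Gauss norms of the coefficients of the characteristic polynomial, so that at every point of $D(R)\times D(\rho)$ all the roots have absolute value at most $\norm Q_{r,\rho}$. The other assertions follow.
\end{proof}

The next lemma compares the equations of two arcs.

\begin{lemm}\label{comparison}
For $r\leq r'$, put $\chi_{r,r'}(\rho)=\norm{F_{r'}}_{r,\rho}$. This defines an increasing bijection of $\R_+^\times$, and $U(r,\rho)\subset U(r',\chi_{r,r'}(\rho))$. There are numbers $\mu(r)\in[0,+\infty]$ such that the following hold.
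\begin{enumerate}[\rm(1)]
\item We have $\chi_{r,r'}(\rho)\geq\rho$, and $\chi_{r,r''}=\chi_{r',r''}\circ\chi_{r,r'}$ for $r''\geq r'$.
\item The quotient $F_{r'}/F_r$ lies in $B_r$ and equals $1$ at the origin. If $\rho<\mu(r)$, it has absolute value $1$ everywhere on $U(r,\rho)$; in particular $\chi_{r,r'}(\rho)=\rho$.
\item Let $t>0$. If $r$ is large enough, then $\mu(r)\geq t$, and $F_{r'}/F_r$ is invertible on $D(t)^2$ for every $r'\geq r$.
\end{enumerate}
\end{lemm}

\begin{proof}
The set $f_1^{-1}(D(R(r)))\cap D(r')$ is the disjoint union of $D(r)$ and of closed discs $D_j$, of degrees $n_j$ over $D(R(r))$. Hence $F_{r'}=F_r\prod H_j$, where $H_j$ is the characteristic polynomial of $f_2$ on $D_j$, scaled so that $H_j(0)=1$. The zero set of $H_j$ is $f(D_j)$.

Since $f$ is injective, $F_r\circ f$ is invertible on $D_j$, so it has constant absolute value $\mu_j$ there. For the same reason $\abs{H_j\circ f}=1$ on $D(r)$. By the symmetry of the resultant, $\Nm H_j$ is a constant multiple of the characteristic polynomial of $F_r\circ f$ on $D_j$, in the variable $w$. So there is a constant $\gamma$ such that the Gauss norm of $\Nm H_j$ is $\gamma\max(\rho,\mu_j)^{n_j}$. If $\rho\neq\mu_j$, this norm is attained at every point where $\abs w=\rho$.

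As $\rho\to0$, the norm $\norm{H_j}_{r,\rho}$ tends to $\abs{H_j\circ f}_r=1$. Lemma \ref{shilov} therefore gives
\[\norm{H_j}_{r,\rho}=\max(1,\rho/\mu_j)^{n_j/n(r)},\]
and shows that this is the value of $\abs{H_j}$ at every point where $\abs{F_r}=\rho\neq\mu_j$. The first assertions and (1) follow; for the composition law, evaluate $F_{r''}$ at $\xi(r,\rho)$ and use continuity at the finitely many excluded values. Let $\mu(r)$ be the infimum of all the $\mu_j$ as $r'$ varies. Then (2) holds.

Finally, take $r$ so large that $R(r)\geq t$ and that $D(r)$ contains the compact set $f^{-1}(D(t)^2)$. Each $H_j$ is then invertible on $D(t)^2$, so it has absolute value $1$ there. As $\partial_yF_r(0)=1$, the function $\abs{F_r}$ takes every value of $(0,t]$ on $D(t)^2$. This forces $\mu_j\geq t$.
\end{proof}

\subsection{Key polynomials}\label{key}
Suppose that $\rho\notin\Gamma_r$, or equivalently that $\delta\notin\Gamma_r$. For a non-zero $Q\in L_r[y]$, let $\nu(Q)$ be the number of its roots, with multiplicity, in the disc of radius $\delta$ around a fixed root of $P_r$. It is the unique index at which the maximum defining $[Q]_{r,\delta}$ is attained, and $\norm Q\in\Gamma_r\delta^{\nu(Q)}$. We omit the indices $r,\rho$ when they are clear.

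A \emph{key polynomial} is a monic $g\in L_r[y]$ of minimal degree $N$ among those with $\nu(g)>0$. It is irreducible. Put $\kappa=\kappa(r,\delta)=\nu(g)$. In an expansion $Q=\sum c_jg^j$ with $\deg c_j<N$, we have $\norm{c_j}=\abs{c_j\circ f}_r$, and the norms of the non-zero terms are distinct modulo $\Gamma_r$. Hence
\[\norm Q=\max_j\abs{c_j\circ f}_r\,\norm g^j .\]
The maximum is attained at a single index $a(Q)$, and $\nu(Q)=\kappa\,a(Q)$. In particular $a$ is additive on products, and $a(Q)\leq(\deg Q)/N$.

The roots of an irreducible polynomial with $\nu>0$ are evenly distributed among the conjugates of our disc. So $\nu(P_r)/\nu(g)=n/N$. We call the integer
\[e=e(r,\rho)=a(P_r)=n/N\]
the \emph{multiplicity} of the tube. The dominant term in the expansion of $P_r$ is then $g^e$:
\begin{equation}\label{power}
\norm{P_r-g^e}<\norm{P_r}=\norm g^e .
\end{equation}

For fixed $r$, the degree $N$ is non-increasing in $\rho$, so $e$ is non-decreasing. For $Q\in B_r$, the slope of $\log\norm Q_{r,\rho}$ in $\log\rho$ is $\nu(Q)/\nu(P_r)=a(Q)/e$. This slope is non-decreasing by Lemma \ref{shilov}. Hence $a(Q)$ is non-decreasing in $\rho$ as well.

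\subsection{Gaps}\label{gaps}
Suppose now that $(r,\rho)$ is generic. Let $\Lambda\subset L_r[y]$ be the space of polynomials of degree $<N$. It embeds isometrically in $\mathscr H(\eta_r)$. For non-zero $c\in\Lambda$, let $d(c)$ be the degree of the dominant monomial of $c\circ f$. We have $d(x)=n$, and non-zero elements are orthogonal over $L_r$ exactly when their degrees $d$ are distinct modulo $n$.

By \ref{orthogonal}, the values of $d$ form $N$ classes modulo $n$. They are stable under addition, since a product of two elements of $\Lambda$ has the same norm as its remainder modulo $g$. So the set of these values is $e\Z$. Consequently every non-zero $Q\in L_r[y]$ satisfies
\begin{equation}\label{ab}
\norm Q\in\Gamma\,r^{e\,b(Q)}\rho^{a(Q)/e}
\end{equation}
for a unique integer $b(Q)$. If $Q\in B_r$, Lemma \ref{shilov} shows that $b(Q)\geq0$, and that $\log\norm Q$ is PL on each plateau, with gradient $(e\,b(Q),a(Q)/e)$.

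Put $\Lambda^+=\Lambda\cap B_r$ and $S=b(\Lambda^+\setminus\{0\})\subset\N$. Since $b(x)=N$, the set $S$ is stable under adding $N$. It meets every class modulo $N$, because Laurent polynomials are dense in $L_r$. We define
\[h=h(r,\rho)=\#(\N\setminus S).\]
For $0\leq j<N$, let $b_j$ be the least element of $S$ congruent to $j$ modulo $N$, so that
\[\sum_jb_j=\frac{N(N-1)}2+Nh.\]
Choose any $u_j\in\Lambda^+$ with $b(u_j)=b_j$. The $u_j$ form an orthogonal basis of $\Lambda$. Let $\Lambda^-$ be the set of sums $\sum c_ju_j$ in which the Laurent series $c_j$ involve only negative powers of $x$. A non-zero element of $\Lambda^-$ has $b\notin S$. Hence
\begin{equation}\label{splitting}
\Lambda^+=\bigoplus_jA_ru_j,\qquad\Lambda=\Lambda^+\oplus\Lambda^- .
\end{equation}

\subsection{The volume}\label{volume}
The function $\kappa(r,\cdot)$ is defined outside a countable set and is a quotient of two monotone functions. It is bounded by $n$, and equals $1$ beyond $\abs{f_2}_r$, where $y$ is a key polynomial. For all $r$ and $\rho$ we put
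\[V(r,\rho)=\log(R\delta)-\int_\delta^\infty\bigl(\kappa(r,t)-1\bigr)\frac{\mathrm dt}t .\]
One may think of $\exp V$ as the size of $\mathrm dx\wedge\mathrm dy$ at $\xi(r,\rho)$, in the spirit of \cite{temkin}; we shall use only the definition.

For fixed $r$, the function $V$ is an increasing bijection from $\R_+^\times$ to $\R$. Since $\log\rho$ has slope $\nu(P_r)=\kappa e$ in $\log\delta$, we have
\begin{equation}\label{slopes}
\frac{\partial\log\rho}{\partial V}=e,\qquad\frac{\partial\log\norm Q}{\partial V}=a(Q).
\end{equation}
By \ref{key}, both $\log\rho$ and $\log\norm Q$, for non-zero $Q\in B_r$, are convex functions of $V$.

\begin{prop}\label{gradient}
\leavevmode
\begin{enumerate}[\rm(1)]
\item If $\rho\notin\Gamma_r$ and $g$ is a key polynomial, then
\[V(r,\rho)=\log(R\norm g)-\frac2N\log\norm{1\wedge y\wedge\dots\wedge y^{N-1}} .\]
\item For every plateau $I$, the function $V$ is PL on $I\times\R_+^\times$. Its gradient at a generic point is $(e(1-2h),1/e)$.
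\item Let $r_*$ be a jump, and let $\chi$ be the common value of $\chi_{r,r_*}$ for $r$ in the preceding plateau. Then
\[V(r_*,\rho)\leq V(r_*,\chi(\rho))\leq\liminf_{r\uparrow r_*}V(r,\rho).\]
\end{enumerate}
\end{prop}

\begin{proof}
Send a polynomial $Q$ of degree $<n$ to the coordinates of the $Q^{[i]}\circ f$ in the basis $(z^j)_{j<n}$. This is an isometric embedding into an $L_r$-space with an orthogonal basis of norms $r^j\delta^i$. Its matrix in the basis $(y^l)$ has entries in $A_r$, which are compatible with restriction along a plateau. Put $W_m=\norm{1\wedge\dots\wedge y^{m-1}}$. By \ref{orthogonal}, $\log W_n$ is a PL function of $(r,\delta)$ on each plateau. So is $\log\rho$, which is strictly increasing in $\delta$. Therefore
\[V^*=\log(R\norm{P_r})-\frac2n\log W_n\]
is a PL function of $(r,\rho)$ on each plateau.

If $\rho\notin\Gamma_r$, the space of polynomials of degree $<n$ is the orthogonal sum of the spaces $g^i\Lambda$ for $i<e$, where $\Lambda$ is as before the space of polynomials of degree $<N$. Since $g$ is monic, $W_n=W_N^e\norm g^{Ne(e-1)/2}$. By \eqref{power}, $V^*$ is thus the right-hand side of (1). Outside a countable set, $N$ and $W_N$ are locally constant in $\delta$, and $g$ remains a key polynomial. So $V^*$ has slope $\kappa$ in $\log\delta$. For large $\delta$ we have $V^*=\log(R\delta)$. Hence $V^*=V$, which proves (1) and the first part of (2).

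At a generic point, $(y^j)_{j<N}$ and $(u_j)$ are two bases of the $A_r$-module $\Lambda^+$. The determinant relating them is invertible, so its norm lies in $\Gamma$. Thus $W_N\in\Gamma r^{e\sum b_j}$. Modulo $\log\Gamma$, formula (1) now reads
\[V\equiv\bigl(n-e(N-1)-2eh\bigr)\log r+\frac1e\log\rho ,\]
and $n=eN$. This completes (2).

The first inequality of (3) holds because $\chi(\rho)\geq\rho$. For the second, let $r_i$ increase to $r_*$, and define $\delta_i$ by $[F_{r_i}]_{r_i,\delta_i}=\rho$. For large $i$ this means $[F_{r_*}]_{r_i,\delta_i}=\chi(\rho)$. So $\delta_i$ tends to the number $\delta_*$ with $[F_{r_*}]_{r_*,\delta_*}=\chi(\rho)$.

Let $t$ lie outside $\Gamma_{r_*}$ and all the $\Gamma_{r_i}$. Approximate a key polynomial for $[\,\cdot\,]_{r_*,t}$ by an element of $K(x)[y]$ and clear denominators. We get $Q\in K[x,y]$ with $\nu(Q)=\kappa(r_*,t)$. The dominant index in the definition of $[Q]_{r,t}$ is unchanged for $r$ near $r_*$. Hence $\kappa(r_i,t)\leq\kappa(r_*,t)$ for large $i$. We conclude by applying Fatou's lemma to the integrals defining $V$, whose integrands are uniformly bounded and supported in a fixed compact set.
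\end{proof}

\begin{lemm}\label{no-gaps}
Let $(r,\rho)$ be generic with $h=0$. Then there is a key polynomial $G\in B_r$ with $G(0)=0$. For every such $G$ and every $E\in\Lambda^+$ with $b(E)=1$, we have $\{E,G\}(0)\neq0$ and
\[V(r,\rho)=\log\frac{\norm E\,\norm G}{\abs{\{E,G\}(0)}}.\]
\end{lemm}

\begin{proof}
Write $g=y^N+c^++c^-$ according to \eqref{splitting}, and put $G=g-c^-\in B_r$. If $c^-\neq0$, then $b(c^-)<0$ because $S=\N$, and $\norm{c^-}\neq\norm g$ because $a(c^-)=0$. Since $b(G)\geq0$, we must have $\norm{c^-}<\norm g$. So $G$ is a key polynomial. As $\norm G\notin\Gamma$, we have $\abs{G(0)}<\norm G$, and we may replace $G$ by $G-G(0)$.

Now let $G$ and $E$ be as in the statement, and put $\sigma=\norm E$. We first show that the curve $Z=\{G=0\}\subset D(R)\times\A^1$ is a disc with coordinate $E$. Identify its algebra $B_r/(G)$ with $\Lambda^+$; the resulting norm is multiplicative. The classes of $1,E,\dots,E^{N-1}$ can serve as the $u_j$ of \ref{gaps}, so they form an orthogonal basis over $A_r$.

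The class of $E^N$ has $b=N$. So the characteristic polynomial $M(x,T)$ of $E$ has the form $T^N-\gamma x+M_1$, with $\abs\gamma R=\sigma^N$ and $\abs{M_1}_{R,\sigma}<\sigma^N$. Weierstrass preparation with respect to $x$ gives
\[M=u\cdot(x-\phi(T))\]
on $D(R)\times D(\sigma)$, where $u$ is invertible of absolute value $\sigma^N/R$. Thus $E$ identifies $Z$ with $D(\sigma)$, and $x=\phi(E)$ on $Z$.

Put $J=\{E,G\}$. On $Z$ we have $\partial_yG\,\mathrm dE=J\,\mathrm dx$, whence
\[\partial_yG=J\phi'(E),\qquad\partial_TM(x,E)=-u\,\phi'(E).\]
Let $\omega\in A_r^\times$ be the determinant of $(y^j)_{j<N}$ in the basis $(E^j)_{j<N}$. The discriminant of $G$ is $\omega^2$ times that of $M$. Since $\phi'\neq0$, the norm of $J/u$ from $\mathscr O(Z)$ to $A_r$ is $\pm\omega^2$. So $J$ is invertible on the disc $Z$, which contains the origin, and $\abs{J(0)}=\abs\omega^{2/N}\sigma^N/R$.

Finally $\norm{1\wedge\dots\wedge y^{N-1}}=\abs\omega\,\sigma^{N(N-1)/2}$, and the formula follows from Proposition \ref{gradient}(1).
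\end{proof}

\subsection{Thickness}
For small $\delta$ we have $\nu(P_r)=1$, hence $e=1$; this holds uniformly for $r$ in a compact part of a plateau. We define the \emph{thickness}
\[\theta(r)=\sup\{\rho\notin\Gamma_r\mid e(r,\rho)=1\}\in(0,+\infty].\]
Let $E_r\in B_r$ be the unique polynomial of degree $<n$ with $E_r\circ f=z$. Our normalizations give $\{E_r,F_r\}(0)=1$.

\begin{lemm}\label{bidisc}
We have $V(r,\rho)\leq\log(r\rho)$, with equality if and only if $\rho\leq\theta(r)$. If $\rho<\theta(r)$, then $(E_r,F_r)$ is an isomorphism from $U(r,\rho)$ onto $D(r)\times D(\rho)$.
\end{lemm}

\begin{proof}
At a generic point with $e=1$ we have $N=n$ and $\Lambda^+\simeq K\{z/r\}$, so $h=0$. Lemma \ref{no-gaps}, applied to $E_r$ and $P_r$, gives $V=\log(r\rho)$. By continuity this holds for every $r$ when $\rho$ is small enough. The first assertion then follows from \eqref{slopes}.

Let $\rho<\rho'<\theta(r)$. For an expansion $Q=\sum c_jF_r^j$ with $\deg c_j<n$, put $\beta(Q)=\sum(c_j\circ f)w^j$. By \ref{key} and continuity, $\beta$ is an isometry from $\norm\cdot_{r,\rho}$ to $\abs\cdot_{r,\rho}$, and likewise for $\rho'$. The tube $U(r,\rho)$ is a Weierstrass domain in a bidisc, so its algebra is the completion of $B_r$ for the supremum norm. Hence $\beta$ extends to a linear isometric bijection $\mathscr O(U(r,\rho))\to K\{z/r,w/\rho\}$.

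Let $\alpha$ be the algebra morphism in the opposite direction given by $(E_r,F_r)$. The series $\beta(E_r^i)-z^i$ is divisible by $w$ and has $\abs\cdot_{r,\rho'}$-norm at most $r^i$. Its $\abs\cdot_{r,\rho}$-norm is therefore at most $r^i\rho/\rho'$. So $\beta\alpha-\mathrm{id}$ has operator norm at most $\rho/\rho'<1$, and $\alpha$ is bijective.
\end{proof}

\subsection{Approximate roots}
For an integer $q\geq1$, put $\lambda_q=1$ if the residue characteristic is zero, and $\lambda_q=\abs q^{-1}\abs p^{-1/(p-1)}$ if it is $p>0$. Then $\bigl|\binom{1/q}j\bigr|\leq\lambda_q^j$ for all $j$, and $\log\lambda_q=O(1+\log q)$. The next lemma is a quantitative form of the approximate root theorem of \cite{am73}.

\begin{lemm}\label{roots}
Let $\rho\notin\Gamma_r$ and let $q$ divide $e(r,\rho)$. There is $G\in B_r$ with $G(0)=0$ such that
\[\norm{F_r-G^q}_{r,\rho'}<\rho'\]
for every $\rho'\notin\Gamma_r$ satisfying $V(r,\rho')>V(r,\rho)+\log\lambda_q$.
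\end{lemm}

\begin{proof}
Let $g$ be a key polynomial at $(r,\rho)$. Put $e=e(r,\rho)$ and $H=P_r-g^e$. If $H\neq0$, then $a(H)<a(P_r)$ on every tube of radius $r$, because $\deg H<n$. By \eqref{slopes}, $\log(\norm H/\norm{P_r})$ has slope at most $-1$ as a function of $V$. It is negative at $\rho$ by \eqref{power}. So at $\rho'$ we have
\[\norm H<\lambda_q^{-1}\norm{P_r},\qquad\norm g^e=\norm{P_r}.\]
From now on, norms and the function $a$ refer to $(r,\rho')$, and $N'$ denotes the degree of a key polynomial there. The last equality gives $a(g)=(\deg g)/N'$.

Consider a Euclidean division $Q=Q_1g^m+Q_2$ in $L_r[y]$. If $Q_1$ and $Q_2$ are non-zero, then $a(Q_2)<a(g^m)\leq a(Q_1g^m)$, so the two summands have different norms. In all cases we get $\norm{Q_1}\leq\norm Q/\norm g^m$.

Let $G_0$ be the polynomial part of the monic $q$-th root of $P_r$ in $A_r(\!(1/y)\!)$; it belongs to $B_r$. In $L_r(\!(1/y)\!)$, that root equals
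\[\sum_{j\geq0}\binom{1/q}jH^jg^{e/q-ej}.\]
Only finitely many terms have a non-zero polynomial part. By the estimate on Euclidean division, for $j\geq1$ this part has norm at most
\[\bigl(\lambda_q\norm H/\norm g^e\bigr)^j\norm g^{e/q}<\norm g^{e/q}.\]
Hence $\norm{G_0-g^{e/q}}<\norm g^{e/q}$, and so $\norm{P_r-G_0^q}<\norm{P_r}$. A scalar multiple $G$ of $G_0$, independent of $\rho'$, thus satisfies the required inequality. Evaluating it at the origin gives $\abs{G(0)}<\norm G$, so it remains true for $G-G(0)$.
\end{proof}

\section{The proofs}\label{proofs}

The main step is to show that thickness, once acquired, is never lost.

\begin{prop}\label{persistence}
Let $r_0$ and $\rho_0$ be positive numbers. Assume that $\rho_0\leq\theta(r_0)$, and that $\rho_0\leq\mu(r)$ for all $r\geq r_0$. Then $\theta(r)\geq\rho_0$ for all $r\geq r_0$.
\end{prop}

\subsection{Proof of Proposition \ref{persistence}}
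All radii below are at least $r_0$. By Lemma \ref{comparison}, for $\rho<\rho_0$ the maps $\chi_{r,r'}$ fix $\rho$ and the tubes $U(r,\rho)$ increase with $r$. By Lemma \ref{bidisc}, $U(r_0,\rho)$ is then a bidisc. We start with two consequences of the presence of this bidisc.

\subsubsection{A transverse disc}\label{transverse}
\emph{Let $(r,\rho)$ be generic with $\rho<\rho_0$, and let $Q\in B_r$ be non-zero with $Q(0)=0$. If $b(Q)=0$, then $a(Q)\geq e$.}

The subset $\Delta=\{E_{r_0}=0\}$ of $U(r_0,\rho)$ is a disc of radius $\rho$ centred at the origin, with coordinate $F_{r_0}$. Let $\zeta$ be its Gauss point. We have $\abs{F_r(\zeta)}=\rho$ by Lemma \ref{comparison}(2). Since $(r,\rho)$ is generic, $\Nm Q$ has a unique monomial of maximal norm. This monomial does not involve $x$, because $b(Q)=0$. So $\Nm Q$ attains its Gauss norm at $\pi(\zeta)$, and $\abs{Q(\zeta)}=\norm Q$ by Lemma \ref{shilov}.

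The restriction of $Q$ to $\Delta$ vanishes at the centre, so $\abs{Q(\zeta)}\in\Gamma\rho^m$ for some integer $m\geq1$. By \eqref{ab}, $a(Q)=em$.

\subsubsection{Tubes without gaps are large}\label{large}
\emph{If $(r,\rho)$ is generic and $h=0$, then}
\[V(r,\rho)\geq\log\bigl(r_0\min(\rho,\rho_0)\bigr).\]
Indeed, take $E$ and $G$ as in Lemma \ref{no-gaps}. For $t<\min(\rho,\rho_0)$, the tube $U(r,\rho)$ contains the bidisc $U(r_0,t)$, whose coordinates have Jacobian $1$ at the origin. The Cauchy estimates give $\abs{\{E,G\}(0)}\leq\norm E\,\norm G/(r_0t)$, and the claim follows.

\subsubsection{Collapse of the volume}\label{collapse}
Suppose that the proposition is false. Choose $r_1$ and $\rho_1\notin\Gamma$ with $\theta(r_1)<\rho_1<\rho_0$. We call a radius $r$ \emph{good} if $r\geq r_1$ and $(r,\rho_1)$ is generic. All but countably many $r\geq r_1$ are good.

Let $r$ be good with $V(r,\rho_1)<\log(r\rho_1)$. Then $e(r,\rho_1)\geq2$ by Lemma \ref{bidisc}. If $h$ were zero, the polynomial $G$ of Lemma \ref{no-gaps} would have $b=0$ and $a=1$, contrary to \ref{transverse}. So $h\geq1$, and $V(\cdot,\rho_1)$ has slope at most $-2$ at $r$.

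The inequality $V(r,\rho_1)<\log(r\rho_1)$ holds at $r_1$, and by Proposition \ref{gradient}(3) the function $V(\cdot,\rho_1)$ cannot increase at a jump. Hence this inequality persists for all $r\geq r_1$, and $V(r,\rho_1)$ decreases to $-\infty$. Put
\[v_0=\log(r_0\rho_1),\qquad X(r)=v_0-V(r,\rho_1).\]
On $[r_1,+\infty)$ we thus have $\theta<\rho_1$, and $X$ increases to $+\infty$.

\subsubsection{A lower bound for the multiplicity}\label{lower}
Let $r$ be good. Take $\rho\notin\Gamma_r$ with $\theta(r)<\rho<\rho_1$, and let $\ell$ be a prime factor of $e(r,\rho)$. If $V(r,\rho_1)-V(r,\rho)$ exceeded $\log\lambda_\ell$, Lemma \ref{roots} would give a function vanishing at the origin with $b=0$ and $a=e/\ell$ at $(r,\rho_1)$. This is excluded by \ref{transverse}.

Let $c$ be the maximum of $\log\lambda_\ell$ over all primes $\ell$. Letting $\rho$ tend to $\theta(r)$, we get
\[0<V(r,\rho_1)-V(r,\theta(r))\leq c .\]
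In residue characteristic zero $c=0$, and the proof is finished. We assume from now on that the residue characteristic is positive.

By \eqref{slopes} and the monotonicity of $e$, we have $\log(\rho_1/\theta(r))\leq c\,e(r,\rho_1)$. Moreover $V(r,\rho_1)\geq\log(r\theta(r))$, so $X(r)\leq\log(\rho_1/\theta(r))$. Hence
\begin{equation}\label{e-lower}
e(r,\rho_1)\geq X(r)/c\qquad\text{for every good }r .
\end{equation}

\subsubsection{Propagation}\label{propagation}
\emph{Let $r_1\leq s\leq s'$ and $\rho\geq\rho_1$, and assume that $V(s,\rho)<v_0$. Then}
\begin{align}
V(s',\chi_{s,s'}(\rho))&\leq V(s,\rho),\label{prop-one}\\
V(s',\rho_1)&\leq V(s,\rho)-2\sqrt{\log(s'/s)\log(\rho/\rho_1)}.\label{prop-two}
\end{align}

By \ref{large}, we have $h\geq1$ at all generic points near a point of a plateau where $\rho\geq\rho_1$ and $V<v_0$. So on every cell adjacent to such a point, the gradient of $V$ is $(\alpha,1/e)$ with $\alpha\leq-e$. For $\tau,\upsilon\geq0$, the derivative of $V$ in the direction $(\tau,-\upsilon)$ is therefore at most
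\[-e\tau-\upsilon/e\leq-2\sqrt{\tau\upsilon}.\]

For \eqref{prop-one}, move from $s$ to $s'$, keeping $\rho$ fixed on each plateau and replacing it by $\chi(\rho)$ at each jump. For \eqref{prop-two}, move along the segment from $(s,\rho)$ to $(s',\rho_1)$. In both cases $V$ does not increase at the jumps, by Proposition \ref{gradient}(3) and because $V$ is $1$-Lipschitz in $\log\rho$. So both paths stay in the region $V<v_0$, and we conclude by integrating the bound on the derivative.

\subsubsection{An upper bound for the multiplicity}\label{upper}
There are arbitrarily large $r$ such that
\[X\bigl(r\exp(2X(r)^{-1/4})\bigr)\leq2X(r).\]
This is Borel's classical argument. Otherwise, iterating $r\mapsto r\exp(2X(r)^{-1/4})$ from a large radius would at least double $X$ at each step, and would produce a bounded sequence on which $X$ is unbounded.

Fix such an $r$, and put
\[Y=X(r),\qquad\tau=Y^{-1/4},\qquad I=[r,r\exp\tau].\]
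We may take $Y$ as large as we wish. The constants implied by $O(\cdot)$ below depend only on $K$.

Let $s\in I$ and $\rho\geq\rho_1$. If $V(s,\rho)<v_0$, then \eqref{prop-two} with $s'=s\exp\tau$ gives $2\sqrt{\tau\log(\rho/\rho_1)}\leq X(s')\leq2Y$. By continuity in $\rho$,
\begin{equation}\label{width}
V(s,\rho)\leq v_0\quad\Longrightarrow\quad\log(\rho/\rho_1)\leq Y^{9/4}.
\end{equation}
Since $\log\rho$ is a convex function of $V$ with slope $e$, it follows that for $\rho\notin\Gamma_s$,
\begin{equation}\label{e-upper}
V(s,\rho)\leq v_0-Y/2\quad\Longrightarrow\quad e(s,\rho)\leq2Y^{5/4}.
\end{equation}

\subsubsection{Choice of an approximate root}\label{choice}
Choose a good $r'\in I$ with $\log(r'/r)\geq\tau/2$, and put $q=e(r',\rho_1)$. By \eqref{e-lower} and \eqref{e-upper},
\[Y/c\leq q\leq2Y^{5/4}.\]
Choose $\rho'\notin\Gamma_{r'}$ with
\[\log\lambda_q<V(r',\rho')-V(r',\rho_1)\leq\log\lambda_q+1=O(\log Y).\]
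For large $Y$ we have $V(r',\rho')\leq v_0-Y/2$. So \eqref{slopes} and \eqref{e-upper} give
\begin{equation}\label{rho-prime}
\log(\rho'/\rho_1)=O(Y^{5/4}\log Y).
\end{equation}

Let $G\in B_{r'}$ be given by Lemma \ref{roots} for $(r',\rho_1)$ and $q$. Thus $G(0)=0$, and $\abs{F_{r'}-G^q}<t$ on $U(r',t)$ for every $t\geq\rho'$ outside $\Gamma_{r'}$. For $s\leq r'$ we evaluate this inequality at $\xi(s,\rho)$, with $t=\chi_{s,r'}(\rho)$. Using continuity, we obtain
\begin{equation}\label{norm-G}
\norm G_{s,\rho}=\chi_{s,r'}(\rho)^{1/q}\qquad\text{whenever }\chi_{s,r'}(\rho)\geq\rho' .
\end{equation}

\subsubsection{The root varies slowly}\label{slow}
Let $s\in[r,r']$ be good, write $\chi=\chi_{s,r'}$, and put $\rho_2=\chi^{-1}(\rho')$. Since $\chi$ fixes $\rho_1$ and $\chi\geq\mathrm{id}$, we have $\rho_1\leq\rho_2\leq\rho'$. By \eqref{e-lower}, the multiplicities $e(s,\rho)$ are at least $Y/c$ for $\rho\geq\rho_1$. So \eqref{slopes} and \eqref{rho-prime} give
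\begin{equation}\label{short}
V(s,\rho_2)-V(s,\rho_1)=O(Y^{1/4}\log Y).
\end{equation}
In particular $V(s,\rho_2)\leq v_0-3Y/4$ for large $Y$.

Define $\rho_3>\rho_2$ by $V(s,\rho_3)=v_0-Y/2$. By \eqref{prop-one} we have $V(r',\chi(\rho_3))<v_0$. Hence \eqref{width} at the radius $r'$, together with \eqref{norm-G}, gives
\[\log\norm G_{s,\rho_3}-\log\norm G_{s,\rho_2}=\frac1q\log\frac{\chi(\rho_3)}{\rho'}\leq\frac{Y^{9/4}}q\leq cY^{5/4}.\]
Now $\log\norm G_{s,\rho}$ is a convex function of $V$ with slope $a(G)$, and $V$ increases by at least $Y/4$ between $\rho_2$ and $\rho_3$. Therefore
\begin{equation}\label{a-small}
a(G)\leq4cY^{1/4}\qquad\text{at }(s,\rho),\text{ for all }\rho\leq\rho_2\text{ outside }\Gamma_s .
\end{equation}
Integrating from $\rho_1$ to $\rho_2$ and using \eqref{short} and \eqref{norm-G}, we get
\begin{equation}\label{G-flat}
\log\norm G_{s,\rho_1}=\frac1q\log\rho'+O(Y^{1/2}\log Y).
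\end{equation}

\subsubsection{The root grows quickly}
Let $s\in[r,r']$ be good. For large $Y$, the bounds \eqref{a-small} and \eqref{e-lower} show that $a(G)<e$ at $(s,\rho_1)$. So $b(G)\geq1$ by \ref{transverse}. The non-decreasing function $s\mapsto\log\norm G_{s,\rho_1}$ thus has slope $e\,b(G)\geq Y/c$ at every good $s\in(r,r')$.

Take two good radii $s<s'$ in $[r,r']$ with $\log(s'/s)\geq\tau/4$. Between them this function increases by at least $Y^{3/4}/(4c)$. For large $Y$ this contradicts \eqref{G-flat}. Proposition \ref{persistence} is proved.\qed

\subsection{Proof of Theorem \ref{theo-tubes}}\label{proof-tubes}
By Lemma \ref{bidisc}, it suffices to show that $\theta(r)\to+\infty$. Let $t>0$. By Lemma \ref{comparison}(3), we have $\mu\geq t$ on some interval $[r_0,+\infty)$. By Proposition \ref{persistence}, $\min(\theta,t)$ is non-decreasing there. It is thus enough to rule out that $\theta<t$ on the whole interval. Assume this, so that $\theta$ is non-decreasing and bounded.

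Let $r>r_0$ with $r\notin\Gamma$. By Lemma \ref{bidisc}, $V$ is not affine near $(r,\theta(r))$. By \ref{pl}, this point lies on exactly one line of a local arrangement adapted to $V$, and that line is not vertical. Near the point, $V=\log(r\rho)$ below the line. Above it, $V$ has gradient $(e(1-2h),1/e)$ for some $e\geq2$ and $h\geq0$.

The line is therefore locally the graph of $\log\theta$. By the continuity of $V$, its slope $m$ satisfies
\[1+m=e(1-2h)+m/e .\]
As $m\geq0$, we must have $h=0$, and then $m=e\geq2$. So the non-decreasing function $\log\theta$ has slope at least $2$ outside a countable set. This contradicts its boundedness.\qed

\subsection{Proof of Theorem \ref{main}}
We first prove (i)$\Rightarrow$(ii) over $K$, for $f$ normalized as in Section \ref{tubes}.

\subsubsection{A global equation}
Let $t<t'$. By Lemma \ref{comparison}(3) and \ref{discs}, for large $r$ and all $r'\geq r$ we have $\abs{F_{r'}/F_r-1}\leq t/t'$ on $D(t)^2$. Hence the $F_r$ converge uniformly on compact sets to an entire function $F$. On any given compact set, $\abs F=\abs{F_r}$ for large $r$. We have $F\circ f=0$.

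Fix $\rho$, and take $r_1$ such that $\rho<\min(\theta(r),\mu(r))$ for all $r\geq r_1$. For $r\geq r_1$ the tubes $U_r=U(r,\rho)$ increase, and every compact subset of $\{\abs F\leq\rho\}$ lies in one of them. On the bidisc $U_r$, each $F_{r'}/F_r$ has the form $1+u$ with $\norm u<1$, by Lemma \ref{comparison}(2). So does the limit $F/F_r$. Therefore $(E_r,F)$ is also an isomorphism from $U_r$ onto $D(r)\times D(\rho)$. Its Jacobian $\{E_r,F\}$ is invertible, of absolute value $1$.

\subsubsection{Trivialization over a disc}
The curve $\Sigma=\{E_{r_1}=0\}\subset U_{r_1}$ is mapped isomorphically onto $D(\rho)$ by $F$. Write the restrictions of $E_r$ and $\{E_r,F\}$ to $\Sigma$ as $\alpha_r(F)$ and $\beta_r(F)$, and put
\[Z_r=\frac{E_r-\alpha_r(F)}{\beta_r(F)}.\]
Then $(Z_r,F)$ is an isomorphism from $U_r$ onto $D(r)\times D(\rho)$. Along $\Sigma$ we have $Z_r=0$ and $\{Z_r,F\}=1$. For $r'\geq r$ we thus have on $U_r$ an expansion
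\[Z_{r'}=Z_r+\sum_{j\geq2}c_j(F)Z_r^j .\]
On each fibre of $F$ in $U_r$, the function $Z_{r'}$ has a single zero, which is simple. By \ref{discs} this gives $\abs{c_j}_\rho\leq r^{1-j}$.

Consequently, for $r_1\leq s\leq r\leq r'$, we have $\abs{Z_r}\leq s$ and $\abs{Z_{r'}-Z_r}\leq s^2/r$ on $U_s$. So the $Z_r$ converge to an analytic function $G_\rho$ on $\{\abs F\leq\rho\}$. On $U_r$ it has an expansion of the same form, with the same bounds. Hence $(G_\rho,F)$ maps $U_r\cap\{\abs{Z_r}\leq r/2\}$ isomorphically onto $D(r/2)\times D(\rho)$. This domain contains $U_s$ as soon as $r\geq2s$. We conclude that $(G_\rho,F)$ is an isomorphism
\[\{\abs F\leq\rho\}\simeq\A^1\times D(\rho).\]
The invertible function $\{G_\rho,F\}$ depends only on $F$ by \ref{discs}, and it equals $1$ on $\Sigma$. So it equals $1$ everywhere.

\subsubsection{Gluing}
In the coordinates $(G_\rho,F)$, the operator $\{\cdot,F\}$ is differentiation with respect to $G_\rho$. Its kernel consists of the functions of $F$, since the characteristic is zero. So for every integer $m\geq1$ we have $G_{m+1}-G_m=\psi_m(F)$ on $\{\abs F\leq m\}$, with $\psi_m\in K\{w/m\}$.

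Subtracting suitable polynomials in $F$ from $G_2,G_3,\dots$ in turn, we may assume that $\abs{\psi_m}_m\leq2^{-m}$. The $G_m$ then converge to an entire function $G$, which differs from $G_m$ by a function of $F$ on $\{\abs F\leq m\}$. Hence $(G,F)$ is an automorphism of $\A^2_K$, with Jacobian $1$.

The zero set of $F$ is the image of $f$, so $G\circ f$ is an automorphism of $\A^1$, hence affine. Its derivative at $0$ is $\{G,F\}(0)=1$. After subtracting a constant from $G$, we get $(G,F)\circ f=(z,0)$.

\subsubsection{Descent}
Let $k$ be any complete non-archimedean field of characteristic zero. If it is trivially valued, (ii) is the theorem of Abhyankar and Moh \cite{am75}: every polynomial closed embedding of the line in the plane over a field of characteristic zero is straightened by a polynomial automorphism.

Otherwise, normalize $f$ by an affine change of coordinates, and choose $Q_0$ with $Q_0\circ f=z$. Let $k_0\subset k$ be the closure of a countable, non-trivially valued subfield containing the coefficients of $f$ and $Q_0$. Let $K$ be a completed algebraic closure of $k_0$. It has a countable dense subfield, so the preceding steps apply and provide $G$ and $F$ over $K$. The $F_r$, and hence $F$, have coefficients in $k_0$.

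The $k_0$-Banach space $K$ is of countable type, so there is a bounded $k_0$-linear projection $K\to k_0$ \cite[\S2.7]{bgr}. Applying it to the coefficients of $G$, we obtain an entire function $G'$ over $k_0$ with $\{G',F\}=1$ and $G'\circ f=z$. Over $K$ the difference $G'-G$ is a function of $F$, so $\Phi=(G',F)$ is an automorphism of $\A^2_K$. Its inverse is entire, and has coefficients in $k_0$ because it is the formal inverse of $\Phi$ at the origin. Thus $\Phi$ is an automorphism over $k_0$, hence over $k$. This proves (i)$\Rightarrow$(ii).

\subsubsection{Positive characteristic}\label{char-p}
Let $k$ have characteristic $p>0$, and let $f$ be the map \eqref{segre}. Put $g=y^p-x^{p+1}$ and $F=g^p-x$. Then $g\circ f=z^p$ and $(y-g^{p+1})\circ f=z$, so $f$ is a closed immersion. The polynomial $F$ vanishes on its image and is monic of degree $p^2=\deg f_1$ in $y$. So it generates the ideal of the image.

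Suppose that there are global analytic coordinates $(z,w)$ on $\A^2_k$ in which $f(z)=(z,0)$. Then $F/w$ is invertible, so $F=\gamma w$ with $\gamma\in k^\times$. From $\mathrm dF=-\mathrm dx$ and $\mathrm dg=-x^p\,\mathrm dx$ we get
\[\frac{\partial g}{\partial w}=\gamma x^p=\gamma\,(g^p-\gamma w)^p .\]
Take Gauss norms $\abs\cdot_{r,1}$ in the coordinates $(z,w)$. We have $\abs g_{r,1}\geq r^p$. The left-hand side has norm at most $\abs g_{r,1}$, whereas for large $r$ the right-hand side has norm $\abs\gamma\,\abs g_{r,1}^{p^2}$. This is a contradiction, which proves (ii)$\Rightarrow$(i).\qed

\subsection{Proof of Corollary \ref{cor}}
For (1), Theorem \ref{main} allows us to assume that $F$ defines the same analytic subspace as $y$. Then $F/y$ is invertible, hence constant.

For (2), let $\Psi=(\Psi_1,\Psi_2)$ be the open immersion. By Theorem \ref{main} we may assume that its image contains $\{y=0\}$. Then $\Psi_2$ defines a subspace isomorphic to $\A^1_k$, so by (1) we may assume that $\Psi_2=y$. The Jacobian $\partial_x\Psi_1$ of $\Psi$ is invertible, hence equal to a constant $\gamma\neq0$. Thus $\Psi=(\gamma x+\psi(y),y)$ for some entire function $\psi$, and this is an automorphism.\qed

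\begin{thebibliography}{BGR84}

\bibitem[AM73]{am73} S.~S. Abhyankar and T.~T. Moh, \emph{Newton--Puiseux expansion and generalized Tschirnhausen transformation I, II}, J. Reine Angew. Math. \textbf{260} (1973), 47--83, and \textbf{261} (1973), 29--54.

\bibitem[AM75]{am75} S.~S. Abhyankar and T.~T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. \textbf{276} (1975), 148--166.

\bibitem[Ber90]{berkovich} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Bha88]{bhatwadekar} S.~M. Bhatwadekar, \emph{Generalized epimorphism theorem}, Proc. Indian Acad. Sci. Math. Sci. \textbf{98} (1988), 109--116.

\bibitem[BGR84]{bgr} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[BF96]{bf} G.~T. Buzzard and J.~E. Forn\ae ss, \emph{An embedding of $\C$ in $\C^2$ with hyperbolic complement}, Math. Ann. \textbf{306} (1996), 539--546.

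\bibitem[FGR96]{fgr} F.~Forstneri\v c, J.~Globevnik and J.-P. Rosay, \emph{Non straightenable complex lines in $\C^2$}, Ark. Mat. \textbf{34} (1996), 97--101.

\bibitem[Kie67]{kiehl} R.~Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967), 256--273.

\bibitem[Mac36]{maclane} S.~MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936), 363--395.

\bibitem[Moh82]{moh} T.~T. Moh, \emph{On two fundamental theorems for the concept of approximate roots}, J. Math. Soc. Japan \textbf{34} (1982), 637--652.

\bibitem[Nag71]{nagata} M.~Nagata, \emph{A theorem of Gutwirth}, J. Math. Kyoto Univ. \textbf{11} (1971), 149--154.

\bibitem[PP03]{popescu} P.~Popescu-Pampu, \emph{Approximate roots}, in Valuation theory and its applications II, Fields Inst. Commun. 33, Amer. Math. Soc., 2003, 285--321.

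\bibitem[Seg57]{segre} B.~Segre, \emph{Corrispondenze di M\"obius e trasformazioni cremoniane intere}, Atti Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. \textbf{91} (1956/57), 3--19.

\bibitem[Suz74]{suzuki} M.~Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\C^2$}, J. Math. Soc. Japan \textbf{26} (1974), 241--257.

\bibitem[Tem16]{temkin} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Simons Symp., Springer, 2016, 195--285.

\end{thebibliography}

\end{document}
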